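\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{prob}{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\define}{\stackrel{\text{def}}{=}}

\begin{document}
\title{On finitely generated groups elementarily equivalent to a residually finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that residual finiteness is not preserved by elementary equivalence of finitely generated groups. More precisely, we construct elementarily equivalent $5$-generated groups $G$ and $H$ such that $G$ is residually finite, while $H$ is not even residually amenable. The group $G$ is an abelian deformation of $H$, and for a single $H$ it can be chosen in continuum many non-isomorphic ways.
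\end{abstract}

\section{Motivation}

The first-order theory of a finitely generated group need not determine it among finitely generated groups. One therefore asks which of its algebraic properties the theory does determine. Let us call a property \emph{elementary} if it passes from any finitely generated group $G$ to every finitely generated group elementarily equivalent to $G$.

Several important properties are elementary. This holds for linearity over a field by Malcev~\cite{Malcev}, for polycyclicity by Sabbagh and Wilson~\cite{SW}, and for hyperbolicity by Sela~\cite{Sela} and Andr\'e~\cite{Andre}. Kazhdan's property (T) is not elementary, since Sela~\cite{Sela} showed that $G\equiv G*\Z$ for every non-cyclic torsion-free hyperbolic group $G$. We consider the following question, which to our knowledge has remained open.

\begin{prob}\label{rf:prob}
Let $G$ and $H$ be elementarily equivalent finitely generated groups. If $G$ is residually finite, must $H$ be residually finite?
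\end{prob}

The answer is yes if $H$ is finitely presented, and also if $G$ is equationally Noetherian (see Remark~\ref{sharp:rem}). So linear and hyperbolic groups provide no counterexample. The closest earlier work concerns infinitely presented groups. Osin~\cite{Osin} used a topological zero-one law to obtain uncountable families of elementarily equivalent finitely generated groups. Recently Kharlampovich, Miasnikov and Osin~\cite{KMO} found such a family among the central extensions of $\Z^2\wr\Z$ with kernel of order $2$. In these families elementary equivalence comes from Baire genericity. Residual finiteness is a Borel property and obeys the same zero-one law, so genericity alone does not settle Problem~\ref{rf:prob}.

We answer the question in the negative, using the idea of \emph{abelian deformations} due to Miasnikov and Sohrabi~\cite{MS}. They change the product of a group of triangular matrices by a $2$-cocycle which is not a coboundary, but becomes one in an ultrapower. This changes the isomorphism type and preserves the theory. Their non-trivial deformations are defined over non-standard rings. To obtain finitely generated groups we use a cocycle with values in an infinite direct sum of finite modules. Each of its coordinates is a coboundary, and a sentence of a given quantifier rank detects only finitely many coordinates. Finite quotients can detect all of them.

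Three other known ideas enter the construction. The first is B.~H.~Neumann's way of placing an infinite direct sum inside a finitely generated group by spacing out the generators~\cite{Neumann,NN}. The second is small cancellation theory on surfaces, due to Schupp~\cite{Schupp} and Olshanskii~\cite{Olsh}. The third is to keep an infinitely presented small cancellation group residually finite by applying the theorems of Wise and Agol at each finite stage, as in the work of Osajda~\cite{Osajda}.

Notation is fixed in Section~\ref{prelim:sec}. The results and the plan of the paper are given in Section~\ref{results:sec}.

\section{Preliminaries and statements of the main results}

\subsection{Preliminaries}\label{prelim:sec}

\subsubsection{Group-theoretic notation}
We write $\N=\{1,2,\ldots\}$, and $\F_2$ for the field with two elements. The center of a group $G$ is $Z(G)$, and $\langle\!\langle S\rangle\!\rangle$ is the normal closure of a subset $S$. Groups act on the left. Modules are written additively, except when they are regarded as subgroups of a non-abelian group.

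If $K$ is a normal subgroup of finite index in a group $\Gamma$, then $\F_2[\Gamma/K]$ is the $\Gamma$-module of all functions $m:\Gamma/K\to\F_2$, with $(gm)(y)=m(g^{-1}y)$. The constant function with value $1$ is denoted by $\one$.

\subsubsection{Partial derivations}
Let $M$ be a $\Gamma$-module. A \emph{derivation} is a map $\delta:\Gamma\to M$ such that
\begin{equation}\label{der:eq}
\delta(gh)=\delta(g)+g\delta(h)
\end{equation}
for all $g,h\in\Gamma$. A \emph{partial derivation} is a map $\delta$ from a finite subset of $\Gamma$ to $M$ which satisfies~\eqref{der:eq} whenever $g$, $h$ and $gh$ lie in its domain.

Every partial derivation is called \emph{$0$-extendible}. A partial derivation with domain $B$ is \emph{$(k+1)$-extendible} if for every $g\in\Gamma$ it has a $k$-extendible extension to $B\cup\{g\}$. By induction on $k$, a $(k+1)$-extendible partial derivation is $k$-extendible. The restriction of a derivation to a finite set is $k$-extendible for all $k$.

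\subsubsection{Model-theoretic terminology}
We write $G\equiv H$ if the groups $G$ and $H$ satisfy the same first-order sentences. We use \L o\'s's theorem and Ehrenfeucht--Fra\"iss\'e games, for which we refer to~\cite{Hodges}. In each round of the $k$-round game Spoiler picks an element of one of the two groups, and Duplicator picks an element of the other. Duplicator wins if the two resulting $k$-tuples satisfy the same equations of the forms $x_i=x_j$ and $x_ix_j=x_l$. If Duplicator has a winning strategy for every $k$, then $G\equiv H$.

\subsection{Statements of the main results}\label{results:sec}

\begin{thm}\label{main:thm}
Let $C$ be a non-trivial elementary abelian $2$-group, finite or countable. There exist $5$-generated groups $G$ and $H$ with the following properties.
\begin{enumerate}
\item $G\equiv H$.
\item $G$ is residually finite.
\item $C$ is a central subgroup of $H$, and $H/C$ is residually finite. Every homomorphism from $H$ to a group without non-abelian free subgroups is trivial on $C$.
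\end{enumerate}
\end{thm}

Thus $C$ is the intersection of all subgroups of finite index in $H$. If $C$ is infinite, then $H$ does not become residually finite modulo any finite normal subgroup.

\begin{corollary}\label{classes:cor}
Let $\mathcal{X}$ be a class of groups which contains all finite groups, and in which no group has a non-abelian free subgroup. Then being residually $\mathcal{X}$ is not an elementary property of finitely generated groups. In particular, neither residual finiteness nor residual amenability is elementary.
\end{corollary}

\begin{thm}\label{many:thm}
For the group $H$ constructed in the proof of Theorem~\ref{main:thm} there are $2^{\aleph_0}$ pairwise non-isomorphic $5$-generated residually finite groups $G$ with $G\equiv H$.
\end{thm}

All these groups $G$ are deformations of $H$ in the following sense. Let a countable group $\Gamma$ act on a group $P$, and put $\Omega=P\rtimes\Gamma$. We write $\bar h$ for the image in $\Gamma$ of $h\in\Omega$. Assume that we are given $\Gamma$-modules $M_i$, $i\in\N$, and a $\Gamma$-invariant subgroup $N\le P$, such that
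\begin{equation}\label{setup:eq}
\prod_{i\in\N}M_i\le Z(P)\quad\text{as a $\Gamma$-module},\qquad M\define\bigoplus_{i\in\N}M_i\le N.
\end{equation}
Let $H=N\rtimes\Gamma\le\Omega$. A map $\beta=(\beta_i):\Gamma\to\prod_i M_i$ is called \emph{admissible} if $\Gamma$ is the union of finite sets $B_1\subseteq B_2\subseteq\cdots$ such that, for each $i$, the restriction of $\beta_i$ to $B_i$ is an $i$-extendible partial derivation. For such a map we call
\[H_\beta\define\{\beta(\bar h)h: h\in H\}\subseteq\Omega\]
an \emph{abelian deformation of $H$}.

\begin{thm}\label{deform:thm}
If $\beta$ is admissible, then $H_\beta$ is a subgroup of $\Omega$ and $H_\beta\equiv H$.
\end{thm}

Section~\ref{deform:sec} proves Theorem~\ref{deform:thm} and gives a criterion for the existence of extendible partial derivations. In Section~\ref{gamma:sec} we define by generators and relations a group $\Gamma$ to which the criterion applies. Theorem~\ref{main:thm} is proved in Section~\ref{main:sec}, and Theorem~\ref{many:thm} in Section~\ref{many:sec}.

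\section{Abelian deformations which preserve the theory}\label{deform:sec}

\subsection{Proof of Theorem~\ref{deform:thm}}

For $g,g'\in\Gamma$ put
\[f(g,g')=\beta(g)+g\beta(g')-\beta(gg').\]
For all large $i$ the elements $g$, $g'$ and $gg'$ lie in $B_i$, and then the $i$'th coordinate of $f(g,g')$ is zero. Hence $f(g,g')\in M$. The subgroup $M$ is normal in $\Omega$. Since the values of $\beta$ are central in $P$, we have
\[\beta(\bar h)h\cdot\beta(\bar h')h'=f(\bar h,\bar h')\,\beta(\bar h\bar h')\,hh',\qquad h,h'\in H.\]
So $h\mapsto\beta(\bar h)hM$ is a homomorphism $H\to\Omega/M$. As $M\le N$, the set $H_\beta$ is the full preimage of the image of this homomorphism. Therefore it is a subgroup.

Fix $k$. We describe a strategy for Duplicator in the $k$-round game on $H$ and $H_\beta$. The two elements chosen in round $j$ will have the same image $g_j\in\Gamma$. After $j$ rounds Duplicator holds, for every $i$, a partial derivation
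\[\delta_i:B_i\cup\{g_1,\ldots,g_j\}\to M_i\]
such that:
\begin{itemize}
\item if $i<k$, then $\delta_i=0$;
\item if $i\ge k$, then $\delta_i$ is $(k-j)$-extendible and agrees with $\beta_i$ on $B_i$.
\end{itemize}
For $j=0$ such maps exist because $\beta$ is admissible.

Suppose that in round $j\le k$ Spoiler picks an element of $H$ or $H_\beta$ with image $g_j$. Duplicator extends every $\delta_i$ to $g_j$, keeping the two conditions, and puts $\delta(g_j)=(\delta_i(g_j))_{i\in\N}$. Since $g_j\in B_i$ for all large $i$, we get $\delta(g_j)-\beta(g_j)\in M$. Consequently $h\mapsto\delta(g_j)h$ is a bijection from the fiber $Ng_j$ of $H$ onto the fiber $\beta(g_j)Ng_j$ of $H_\beta$. Duplicator answers according to this bijection.

At the end we have elements $h_1,\ldots,h_k\in H$ and $h_j'=\delta(g_j)h_j\in H_\beta$. Clearly $h_a=h_b$ if and only if $h'_a=h'_b$. If $g_ag_b\ne g_c$, then both $h_ah_b=h_c$ and $h'_ah'_b=h'_c$ fail. If $g_ag_b=g_c$, then~\eqref{der:eq} holds for these elements in every coordinate, so that
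\[h'_ah'_b=\bigl(\delta(g_a)+g_a\delta(g_b)\bigr)h_ah_b=\delta(g_c)h_ah_b.\]
This equals $h'_c$ exactly when $h_ah_b=h_c$. So Duplicator wins. \qed

\begin{rem}
The first paragraph of the proof shows that $H_\beta$ is isomorphic to the set $H$ with the product $h*h'=f(\bar h,\bar h')hh'$. The $2$-cocycle $f$ takes values in $\bigoplus M_i$. It is a coboundary over $\prod M_i$, but in general not over $\bigoplus M_i$.
\end{rem}

\subsection{Partial derivations from ultraproducts}

The next lemma plays the part that the splitting of cocycles in an ultrapower plays in~\cite[Section 7]{MS}.

\begin{lemma}\label{ultra:lem}
For all $n,k\in\N$ there is a number $s(n,k)\in\N$ with the following property. Let $K$ be a normal subgroup of index $n$ in a group $\Gamma$. Assume that $\gamma\in K\cap Z(\Gamma)$ is not a product of $s(n,k)$ squares of elements of $K$. Then the map $\gamma\mapsto\one$, with domain $\{\gamma\}$, is a $k$-extendible partial derivation with values in $\F_2[\Gamma/K]$.
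\end{lemma}

\begin{proof}
Otherwise, for every $s\in\N$ there is a triple $(\Gamma_s,K_s,\gamma_s)$ for which the conclusion fails, although $\gamma_s$ is not a product of $s$ squares in $K_s$. Passing to a subsequence, we may identify all the quotients $\Gamma_s/K_s$ with one finite group $X$. Let $(\Gamma^*,K^*,\gamma^*)$ be a non-principal ultraproduct of these triples. Then $\Gamma^*/K^*=X$, the element $\gamma^*\in K^*$ is central, and it is not a product of any finite number of squares in $K^*$.

The quotient of $K^*$ by the subgroup generated by its squares is a vector space over $\F_2$. Hence there is a homomorphism $\theta:K^*\to\F_2$ with $\theta(\gamma^*)=1$. Choose a transversal $\tau:X\to\Gamma^*$ and define $\delta:\Gamma^*\to\F_2[X]$ by
\[\delta(g)(y)=\theta\bigl(\tau(y)^{-1}g\,\tau(g^{-1}y)\bigr),\qquad y\in X.\]
Then $\delta(gh)(y)=\delta(g)(y)+\delta(h)(g^{-1}y)$, so $\delta$ is a derivation. Also $\delta(\gamma^*)=\one$. Therefore $\gamma^*\mapsto\one$ is $k$-extendible.

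Expand the language of groups by a constant for $\gamma$ and by predicates for the $n$ cosets of $K$. Since $\F_2[X]$ is finite, the conclusion of the lemma is expressed by a sentence
\[\forall g_1\bigvee_{m_1\in\F_2[X]}\cdots\ \forall g_k\bigvee_{m_k\in\F_2[X]}\Psi_{m_1,\ldots,m_k}(g_1,\ldots,g_k).\]
Here the quantifier-free formula $\Psi_{m_1,\ldots,m_k}$ says that $\gamma\mapsto\one$, $g_j\mapsto m_j$ is a well-defined partial derivation. By \L o\'s's theorem this sentence holds in some $\Gamma_s$, a contradiction.
\end{proof}

\section{Generators and relations for the group $\Gamma$}\label{gamma:sec}

From now on $C$ is as in Theorem~\ref{main:thm}, and $F$ is the free group with basis $u,v,x$. The aim of this section is the following statement.

\begin{proposition}\label{gamma:prop}
There exist a quotient $\Gamma$ of $F$ containing $C$ as a central subgroup, normal subgroups $K_i$ of finite index in $\Gamma$, and elements $\gamma_i\in C\setminus\{1\}$, $i\in\N$, such that:
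\begin{enumerate}
\item[(a)] every non-trivial element of $C$ equals $\gamma_i$ for infinitely many $i$;
\item[(b)] every homomorphism from $\Gamma$ to a group without non-abelian free subgroups is trivial on $C$;
\item[(c)] $\bigcap_i K_i=C$ and $|\Gamma:K_i|\ge i$;
\item[(d)] $\gamma_i$ is not a product of $s(|\Gamma:K_i|,7^i+i)$ squares of elements of $K_i$.
\end{enumerate}
\end{proposition}

By (b) and (c), each $\gamma_i$ is a product of some number of squares in $K_i$. Condition (d) says that this number is very large compared with the index of $K_i$.

\subsection{The relators}

We use the standard notions of a piece and of the condition $C'(1/6)$, see~\cite[Chapter V]{LS}. We need two known results.

\begin{thm}[Asphericity, see~\cite{LS,CCH}]\label{asph:thm}
Let $\{r_l\}$ be a family of cyclically reduced words in $F$ which satisfies $C'(1/6)$. Assume that no $r_l$ is a proper power, and that no two of them are conjugate up to inversion. If $R=\langle\!\langle\{r_l\}\rangle\!\rangle$, then $R/[R,F]$ is free abelian, and the images of the $r_l$ form a basis.
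\end{thm}

\begin{thm}[\cite{Wise,Agol,HW,MZ}]\label{good:thm}
Let $\Lambda$ be a group with a finite $C'(1/6)$ presentation. Then $\Lambda$ is residually finite, and every class in $H^2(\Lambda,\F_2)$ is inflated from a finite quotient of $\Lambda$.
\end{thm}

Let us recall how the second statement is assembled. The group $\Lambda$ is hyperbolic, and acts properly and cocompactly on a CAT(0) cube complex~\cite{Wise}. So it is virtually compact special~\cite{Agol}. Such groups are residually finite~\cite{HW} and cohomologically good in the sense of Serre (see~\cite{MZ}), and goodness contains the assertion about $H^2$.

Our relators have the following form. Let $W_l$ be non-empty reduced words in $u,v$, and let $n_l$, $d_l$ be integers with
\begin{equation}\label{param:eq}
n_l\ge7,\qquad d_l\ge4n_l,\qquad d_{l+1}\ge2d_l.
\end{equation}
The index $l$ runs over $\N$ or over a finite initial segment of it. Put
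\begin{equation}\label{rel:eq}
r_l=\prod_{j=0}^{n_l-1}W_l\,x^{d_l+4j}\;W_l\,x^{-(d_l+4j+1)}\;W_l\,x^{-(d_l+4j+2)}\;W_l\,x^{d_l+4j+3}.
\end{equation}
The exponent sum of $x$ in $r_l$ is zero. Hence
\begin{equation}\label{ncl:eq}
r_l\in\langle\!\langle W_l\rangle\!\rangle.
\end{equation}

\begin{lemma}\label{pieces:lem}
Every piece in $r_l$ has length less than $|r_l|/n_l$. The family $\{r_l\}$ satisfies the hypotheses of Theorem~\ref{asph:thm}.
\end{lemma}

\begin{proof}
The words $r_l$ are cyclically reduced. The absolute values of the exponents of $x$ in $r_l$ are distinct and lie in $[d_l,2d_l)$. So each absolute value occurs at most once in the whole family. It follows that no $r_l$ is a proper power, and no two are conjugate up to inversion. It also follows that a piece cannot contain a whole $x$-syllable together with a letter on each side of it. Thus a piece lies in a subword $(x^{d}W_lx^{d'})^{\pm1}$, and its length is less than $4d_l+|W_l|$. On the other hand $|r_l|\ge4n_l(d_l+|W_l|)$.
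\end{proof}

\begin{lemma}\label{central:lem}
For any choice of elements $\gamma_l\in C$, the group $C$ embeds in
\[(F\times C)/\langle\!\langle\{r_l\gamma_l^{-1}\}\rangle\!\rangle\]
as a central subgroup, and the quotient by it is $F/\langle\!\langle\{r_l\}\rangle\!\rangle$.
\end{lemma}

\begin{proof}
By Theorem~\ref{asph:thm} there is a homomorphism $\psi:R\to C$ which is trivial on $[R,F]$ and sends $r_l$ to $\gamma_l$. The set $\{r\psi(r)^{-1}:r\in R\}$ is a normal subgroup of $F\times C$. It contains every $r_l\gamma_l^{-1}$ and meets $C$ trivially. The rest is clear.
\end{proof}

\subsection{Products of squares}

For an infinite family~\eqref{rel:eq} put
\[\Lambda=F/\langle\!\langle r_1,r_2,\ldots\rangle\!\rangle,\qquad\Lambda_i=F/\langle\!\langle r_1,\ldots,r_i\rangle\!\rangle.\]
The following lemma is an instance of small cancellation theory on surfaces~\cite{Schupp,Olsh}. We include a proof in the language of pictures, for which see~\cite{BP}.

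\begin{lemma}\label{lift:lem}
Let $s,i\in\N$, and assume that $n_l>6s$ for all $l>i$. Then every solution of the equation $y_1^2\cdots y_s^2=1$ in $\Lambda$ is the image of a solution in $\Lambda_i$.
\end{lemma}

\begin{proof}
A solution is a homomorphism $\pi_1(\Sigma)\to\Lambda$, where $\Sigma$ is the closed non-orientable surface with $\chi(\Sigma)=2-s$. Since $\Lambda_i\to\Lambda$ is onto, it suffices to lift a conjugate of this homomorphism.

The homomorphism is induced by a map from $\Sigma$ to the presentation complex of $\Lambda$. By transversality we may assume that the map is described by a picture. That is, finitely many disjoint discs in $\Sigma$ are mapped onto $2$-cells by characteristic maps, and the rest of $\Sigma$ is mapped to the $1$-skeleton. There the preimage of the midpoints of the edges consists of disjoint circles and arcs, each transversely oriented and labelled by a generator. The ends of the arcs on the boundary of a disc spell its relator. Among all such maps inducing our homomorphism up to conjugacy, choose one with the least number of discs.

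We claim that the two ends of an arc cannot correspond to the same position in the same relator. Suppose they do. A position occurs only once on each disc, so the ends lie on two distinct discs, and these are mirror images of each other along the arc. A regular neighbourhood of the two discs and the arc is a disc whose boundary label is freely trivial. We redefine the map on this neighbourhood so that it goes into the $1$-skeleton. The induced homomorphism does not change, because $\pi_1(\Sigma)$ is generated by loops outside the neighbourhood. This contradicts minimality.

If there are no discs, the homomorphism lifts to $F$. Otherwise we ignore the circles, and regard the discs and the arcs as the vertices and edges of a graph in $\Sigma$. No complementary region is a monogon, since the relators are cyclically reduced. Two arcs bounding a bigon are called parallel. By the claim, a sequence of consecutive parallel arcs spells a piece. Replace each maximal such sequence by one edge. Suppose that the new graph has $V$ vertices, $E$ edges, and $T$ complementary regions which are open discs. Each of these regions has at least three sides, so $3T\le2E$. The remaining regions have non-positive Euler characteristic. Therefore
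\[2-s\le V-E+T\le V-\frac{E}{3}=\sum_{p}\Bigl(1-\frac{\deg p}{6}\Bigr),\]
where $p$ runs over the vertices.

If the vertex $p$ is labelled by $r_l$, then a cyclic permutation of $r_l$ is a product of $\deg p$ pieces. By Lemma~\ref{pieces:lem}, $\deg p>n_l\ge7$. So all terms of the sum are negative, and each of them is at least $2-s$. This gives $n_l<\deg p\le6(s-1)$, and hence $l\le i$. Thus $\Sigma$ is mapped into the presentation complex of $\Lambda_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{gamma:prop}}

Enumerate as $(w_l,\gamma_l)$, $l\in\N$, all pairs consisting of a non-trivial element of $\langle u,v\rangle\le F$ and a non-trivial element of $C$. Then (a) holds.

We construct by induction on $i$ a relator $r_i$, a finite group $\Phi_i$, and an epimorphism
\[\varphi_i:\Gamma_i\define(F\times C)/\langle\!\langle r_1\gamma_1^{-1},\ldots,r_i\gamma_i^{-1}\rangle\!\rangle\longrightarrow\Phi_i.\]
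We write $X_i=\Phi_i/\varphi_i(C)$ and $s_i=s(|X_i|,7^i+i)$. We require that:
\begin{enumerate}
\item[(i)] $\varphi_i(\gamma_i)\ne1$;
\item[(ii)] the induced map $\Lambda_i\to X_i$ is injective on the ball of radius $i$ with respect to $u,v,x$;
\item[(iii)] $\varphi_j(r_i)=1$ and $n_i>6s_j$ for all $j<i$.
\end{enumerate}

Assume that this has been done for all $j<i$. Let $W_i$ be the reduced form of $w_i^{e}$, where $e=\prod_{j<i}|\Phi_j|$. Choose $n_i$ and then $d_i$ so large that~\eqref{param:eq} and the inequalities in (iii) hold, and define $r_i$ by~\eqref{rel:eq}. For $j<i$ we have $\varphi_j(W_i)=1$, so $\varphi_j(r_i)=1$ by~\eqref{ncl:eq}. This gives (iii).

By Lemma~\ref{central:lem}, $\Gamma_i$ is a central extension of $\Lambda_i$ with kernel $C$. Take a subgroup $C_i$ of index $2$ in $C$ which does not contain $\gamma_i$. By Theorem~\ref{good:thm} the central extension $\Gamma_i/C_i$ of $\Lambda_i$ is the pullback of a central extension of a finite group. Hence $\Gamma_i$ has a finite quotient in which $\gamma_i$ survives. By the same theorem $\Lambda_i$ has a finite quotient in which the ball of radius $i$ embeds. Let $\Phi_i$ be the image of $\Gamma_i$ in the direct product of these two quotients. Then (i) and (ii) hold, and the induction is complete.

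Now put
\[\Gamma=(F\times C)/\langle\!\langle r_l\gamma_l^{-1}:l\in\N\rangle\!\rangle.\]
By Lemma~\ref{central:lem}, $C$ is a central subgroup of $\Gamma$ and $\Gamma/C=\Lambda$. Every non-trivial element of $C$ is the image of some $r_l$, so $\Gamma$ is generated by $u,v,x$. By (iii) the map $\Lambda_i\to X_i$ factors through $\Lambda$. Let $K_i$ be the kernel of the composition $\Gamma\to\Lambda\to X_i$.

To prove (b), consider a homomorphism from $\Gamma$ to a group without non-abelian free subgroups. It kills some non-trivial reduced word $w$ in $u,v$. Given $\gamma\in C\setminus\{1\}$, take $l$ with $(w_l,\gamma_l)=(w,\gamma)$. The homomorphism kills $W_l$. By~\eqref{ncl:eq} it kills $r_l$, which equals $\gamma$ in $\Gamma$.

To prove (c), note that a word of length at most $i$ which is non-trivial in $\Lambda$ is non-trivial in $\Lambda_i$, and hence in $X_i$ by (ii). So $\bigcap_iK_i=C$. The element $x$ has infinite order in $\Lambda_i$, since its exponent sum in each relator is zero. So (ii) also gives $|X_i|\ge i$.

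To prove (d), suppose that $\gamma_i=y_1^2\cdots y_s^2$, where $s=s_i$ and all $y_j\in K_i$. The images of the $y_j$ in $\Lambda$ solve the equation of Lemma~\ref{lift:lem}, and that lemma applies by (iii). Hence there are $z_1,\ldots,z_s\in\Gamma_i$ such that $z_j$ and $y_j$ have the same image in $\Lambda$, and
\[z_1^2\cdots z_s^2=\gamma\quad\text{in $\Gamma_i$, for some $\gamma\in C$}.\]
The image of $z_j$ in $\Gamma$ differs from $y_j$ by an element of $C$. As $C$ is central and has exponent $2$, mapping this equality to $\Gamma$ gives $\gamma=\gamma_i$. On the other hand $y_j\in K_i$ means that $z_j$ has trivial image in $X_i$. Thus $\varphi_i(z_j)\in\varphi_i(C)$ and $\varphi_i(z_j)^2=1$. It follows that $\varphi_i(\gamma_i)=1$, which contradicts (i). \qed

\section{Proof of Theorem~\ref{main:thm}}\label{main:sec}

Let $\Gamma$, $K_i$ and $\gamma_i$ be given by Proposition~\ref{gamma:prop}, and let $X_i=\Gamma/K_i$.

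\subsection{The group $H$}

Let $U=UT_3(\F_2)$ be the group of upper unitriangular $3\times3$ matrices over $\F_2$. It is generated by the transvections $t_{12}$ and $t_{23}$. Their commutator $t_{13}$ generates $Z(U)\cong\F_2$. The group $\Gamma$ acts by translations on
\[P=\prod_{i\in\N}U^{X_i},\]
and $C$ acts trivially. Put $\Omega=P\rtimes\Gamma$ and $M_i=Z(U)^{X_i}$. We identify $M_i$ with $\F_2[X_i]$. For each $i$ there is a natural homomorphism from $\Omega$ to a finite group,
\[\pi_i:\Omega\to U^{X_i}\rtimes X_i.\]
By Proposition~\ref{gamma:prop}(c),
\begin{equation}\label{ker:eq}
\bigcap_{i\in\N}\ker\pi_i=C\le\Gamma\le\Omega.
\end{equation}

Since $|X_i|\ge i$, we can choose $g_1,g_2,\ldots\in\Gamma$ in turn so that
\begin{equation}\label{spacing:eq}
g_jK_j\ne g_iK_j\qquad\text{whenever } i<j.
\end{equation}
Define $a,b\in P$ as follows. The $i$'th component of $a$ takes the value $t_{12}$ at the identity of $X_i$, and is trivial elsewhere. The $i$'th component of $b$ takes the value $t_{23}$ at $g_iK_i$, and is trivial elsewhere. Let $N\le P$ be generated by all $\Gamma$-translates of $a$ and $b$, and let
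\[H=N\rtimes\Gamma=\langle a,b,u,v,x\rangle.\]

\begin{lemma}\label{N:lem}
The group $N$ contains $M=\bigoplus_iM_i$. No element of $N$ has $i$'th component $\one\in M_i$ for infinitely many $i$.
\end{lemma}

\begin{proof}
Consider the commutator of $g_iag_i^{-1}$ and $b$. If $g_iK_j\ne g_jK_j$, its $j$'th component is trivial. Otherwise this component is the element of $M_j$ supported at the single point $g_jK_j$. By~\eqref{spacing:eq} the commutator lies in $M_1\oplus\cdots\oplus M_i$. Its $i$'th component generates the $\Gamma$-module $M_i$. So $M_i\le N$ by induction on $i$.

If an element of $N$ is a product of $m$ translates of $a^{\pm1}$ and $b^{\pm1}$, then each of its components is supported on at most $m$ points. The function $\one\in M_i$ is supported on $|X_i|\ge i$ points. This proves the second statement.
\end{proof}

In particular we are in the situation~\eqref{setup:eq}. The subgroup $C$ is central in $H$, and $H/C$ is residually finite by~\eqref{ker:eq}. Since $\Gamma\le H$, Proposition~\ref{gamma:prop}(b) now gives part (3) of the theorem.

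\subsection{The group $G$}

Let $B_i$ be the ball of radius $i$ in $\Gamma$ with respect to $u,v,x$. It has at most $7^i$ elements. By Proposition~\ref{gamma:prop}(d) and Lemma~\ref{ultra:lem}, the map $\gamma_i\mapsto\one\in M_i$ is a $(7^i+i)$-extendible partial derivation. Adding the elements of $B_i$ to its domain one at a time, we obtain an $i$-extendible partial derivation on $B_i\cup\{\gamma_i\}$. Extend it by zero to a map $\beta_i:\Gamma\to M_i$. Restrictions of $i$-extendible partial derivations are $i$-extendible, so $\beta=(\beta_i)$ is admissible. Moreover
\begin{equation}\label{beta:eq}
\beta_i(\gamma_i)=\one\qquad\text{for all } i.
\end{equation}
We put $G=H_\beta$. By Theorem~\ref{deform:thm}, $G$ is a group and $G\equiv H$.

\begin{lemma}\label{gen:lem}
The group $G$ is generated by $a$, $b$, $\beta(u)u$, $\beta(v)v$ and $\beta(x)x$.
\end{lemma}

\begin{proof}
Equation~\eqref{der:eq} gives $\beta(1)=0$, so the kernel of $G\to\Gamma$ is $N$. The subgroup generated by the five elements maps onto $\Gamma$. For $y\in\{u,v,x\}$ the elements $\beta(y)y$ and $y$ act on $P$ in the same way. So this subgroup contains all translates of $a$ and $b$, and therefore contains $N$.
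\end{proof}

\begin{lemma}\label{rf:lem}
The group $G$ is residually finite.
\end{lemma}

\begin{proof}
By~\eqref{ker:eq} it suffices to show that $G\cap C=1$ in $\Omega$. Suppose that $1\ne\gamma\in G\cap C$. The fiber of $G$ over $\gamma$ is $\beta(\gamma)N\gamma$, so $\beta(\gamma)\in N$. By Proposition~\ref{gamma:prop}(a) and~\eqref{beta:eq}, the $i$'th component of $\beta(\gamma)$ is $\one$ for infinitely many $i$. This contradicts Lemma~\ref{N:lem}.
\end{proof}

This completes the proof of Theorem~\ref{main:thm}. Corollary~\ref{classes:cor} follows, since $G$ is residually $\mathcal{X}$ and $H$ is not. \qed

\begin{rem}\label{sharp:rem}
In any counterexample to Problem~\ref{rf:prob} the group $H$ is infinitely presented, and $G$ is not equationally Noetherian. Here is the standard argument. If either condition fails, the defining relations of $H$ are equivalent, as a system of equations over $G$, to finitely many of them. Given a word $w$ which is non-trivial in $H$, an existential sentence says that this finite system has a solution with $w\ne1$. The sentence holds in $H$, and so in $G$. Thus $H$ is residually $G$, and hence residually finite.
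\end{rem}

\section{Continuum many residually finite deformations of $H$}\label{many:sec}

\emph{Proof of Theorem~\ref{many:thm}.} We keep the notation of Section~\ref{main:sec}. Fix $\gamma\in C\setminus\{1\}$. The set of all $i$ such that $\gamma_i=\gamma$ and $\gamma\in B_i$ is infinite. Split it into two infinite parts, and let $J$ be one of them. For $I\subseteq J$ let $\beta^I$ be obtained from $\beta$ by replacing $\beta_i$ with the zero map for each $i\in I$. Then $\beta^I$ is admissible, so $G_I\define H_{\beta^I}$ is elementarily equivalent to $H$. For every $\gamma'\in C\setminus\{1\}$ infinitely many components of $\beta^I(\gamma')$ are still equal to $\one$. So the proofs of Lemmas~\ref{gen:lem} and~\ref{rf:lem} show that $G_I$ is residually finite and is generated by the tuple
\[\bar g_I=(a,\ b,\ \beta^I(u)u,\ \beta^I(v)v,\ \beta^I(x)x).\]
We claim that for distinct $I$ these tuples satisfy distinct sets of relations.

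Let $i\in J$, and let $\partial_i:F\to M_i$ be the derivation which agrees with $\beta_i$ on $u,v,x$. We first show that $\partial_i(\rho_i)\ne0$ for some $\rho_i$ in the kernel of $F\to\Gamma$. If not, $\partial_i$ induces a derivation of $\Gamma$. By induction on word length this derivation agrees with $\beta_i$ on $B_i$, so it sends $\gamma$ to $\one$. Then $g\mapsto(\partial_i(g),gK_i)$ is a homomorphism from $\Gamma$ to the finite group $M_i\rtimes X_i$ which does not kill $\gamma$. This contradicts Proposition~\ref{gamma:prop}(b).

Now let $I,I'\subseteq J$ and $i\in I\setminus I'$. Evaluate $\rho_i$ at the last three entries of $\bar g_I$ and of $\bar g_{I'}$. The two values $m$ and $m'$ lie in $N$. Their $i$'th components are $0$ and $\partial_i(\rho_i)$ respectively, so $m\ne m'$. Write $m$ as a product $\mu$ of conjugates of $a^{\pm1}$ and $b^{\pm1}$ by words in the last three generators. The action of these three generators on $P$ does not depend on $I$, so $\mu$ takes the value $m$ at both tuples. Hence the relation $\rho_i=\mu$ holds for $\bar g_I$ and fails for $\bar g_{I'}$. This proves the claim.

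A countable group has only countably many generating $5$-tuples. So each isomorphism class contains $G_I$ for at most countably many $I$, and the groups $G_I$ fall into $2^{\aleph_0}$ isomorphism classes. \qed

\end{document}
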